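\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathabx,enumerate}
\usepackage[margin=1.15in]{geometry}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{maincor}[theorem]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\HM}{\widecheck{\mathit{HM}}}
\newcommand{\SWF}{\operatorname{SWF}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sq}{\operatorname{Sq}}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
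\newcommand{\fz}{\mathfrak z}

\begin{document}

\title{Cobordism maps in two Seiberg-Witten Floer homologies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for spin$^c$ rational homology 3-spheres and with $\Z/2$ coefficients, monopole Floer homology and the $S^1$-equivariant homology of the Seiberg-Witten Floer spectrum are isomorphic as functors: the relative Bauer-Furuta invariant of any cobordism with $b_1=0$ induces the cobordism map of Kronheimer and Mrowka.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\ft)$ be a connected spin$^c$ cobordism from $(Y_0,\fs_0)$ to $(Y_1,\fs_1)$, where the $Y_i$ are rational homology 3-spheres and $b_1(X)=0$. The Seiberg-Witten equations attach two maps to $X$. Kronheimer and Mrowka \cite{KM} count solutions on $X$ with cylindrical ends attached, and obtain a homomorphism of monopole Floer homology groups
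\[
\HM(X,\ft):\HM_*(Y_0,\fs_0)\to\HM_*(Y_1,\fs_1).
\]
Manolescu \cite{Man03,Man07} uses finite-dimensional approximation, with a gauge condition later supplied by Khandhawit \cite{Kh}, and obtains an $S^1$-equivariant stable map
\[
\Psi(X,\ft):\Sigma^{d\C}\SWF(Y_0,\fs_0)\to\Sigma^{b^+(X)\R}\SWF(Y_1,\fs_1),\qquad d=\frac{c_1(\ft)^2-\sigma(X)}8,
\]
called the relative Bauer-Furuta invariant. Composing with Thom isomorphisms gives a map $\Psi(X,\ft)_*$ on Borel homology. Both maps have degree $2d-b^+(X)$.

For closed 4-manifolds, Bauer and Furuta \cite{BF} showed that their invariant recovers the Seiberg-Witten invariant. For 3-manifolds, Lidman and Manolescu \cite{LM} constructed an isomorphism
\begin{equation}\label{eq:LM}
\widetilde H^{S^1}_*(\SWF(Y,\fs))\simeq\HM_*(Y,\fs).
\end{equation}
Its compatibility with the map from $\overline{\mathit{HM}}$ is spelled out by Behrens \cite{Beh}. Analogues of (\ref{eq:LM}) have been proved by Pandit \cite{Pan} for Lin's $\operatorname{Pin}(2)$-equivariant theory \cite{Lin}, and by Xiao \cite{Xiao} for real Seiberg-Witten theory. These results concern one 3-manifold at a time, and leave open whether the two cobordism maps agree. The gap matters in practice. For instance, Dai, Sasahira and Stoffregen \cite{DSS} redo the proof of the lattice homology isomorphism for spectra, because the known identifications of Floer groups were not known to respect cobordism maps.

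Our main result identifies the two maps over $\F=\Z/2$. All homology below has coefficients in $\F$, and each 3-manifold comes with the metric used to define its spectrum.

\begin{theorem}\label{thm:main}
For every spin$^c$ rational homology sphere $(Y,\fs)$ there is an isomorphism of absolutely graded $\F[U]$-modules
\[
\Phi_Y:\widetilde H^{S^1}_*(\SWF(Y,\fs))\to\HM_*(Y,\fs),
\]
such that every connected spin$^c$ cobordism $(X,\ft)$ between rational homology spheres with $b_1(X)=0$ satisfies
\[
\Phi_{Y_1}\circ\Psi(X,\ft)_*=\HM(X,\ft)\circ\Phi_{Y_0}.
\]
\end{theorem}

There is no restriction on $b^+(X)$. The theorem forces the maps of Kronheimer and Mrowka to respect structure that comes from the spectrum. For an integral homology sphere $Y$, let $\Sq$ be the total Steenrod square on $\HM^*(Y)$, transported from Borel cohomology by $\Phi_Y$.

\begin{maincor}\label{cor:sq}
If $Y_0$ and $Y_1$ are integral homology spheres, the map $f=\HM^*(X,\ft)$ on Floer cohomology satisfies
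\[
f(\Sq y)=(1+U)^d\,\Sq(f(y)).
\]
In particular, $f\Sq^1=\Sq^1f$ and $f\Sq^2=(\Sq^2+dU)f$.
\end{maincor}

We do not treat integer coefficients or the $\operatorname{Pin}(2)$-equivariant theory. The map $\Phi_Y$ uses the same correspondence of stationary points as (\ref{eq:LM}), but we neither use nor prove that the two isomorphisms coincide.

Our construction resembles one of Pandit \cite{Pan}. He lets the approximation vary along the cylinder, and reads the solutions of the resulting equation as a chain map between two complexes. In our setting, a cobordism lies at the place where the equation changes. Our \emph{interpolating moduli spaces} use one approximation on the incoming end, a second on $X$, and a third on the outgoing end. With finite cutoffs they compute $\Psi(X,\ft)_*$, and with no cutoffs they are the moduli spaces of \cite{KM}. The proof has the following steps.

First:
\begin{enumerate}[(1)]
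\item Filter the Conley index of the approximate flow by stable manifolds, and identify the resulting complex with the monopole Floer complex. This gives an isomorphism $\Phi^\lambda$ depending on an eigenvalue cutoff $\lambda$.
\item Show that $\Phi^\lambda$ matches the classes coming from the $S^1$-fixed set with those coming from $\overline{\mathit{HM}}$.
\end{enumerate}
These steps are a variant of the argument of \cite{LM}, from which we take the approximation of the perturbed flow, the comparison of gradings, and the use of the inverse function theorem. The filtration is the usual device for comparing Morse and Conley homology \cite{Sal90}. We give a direct proof because we need an explicit formula for $\Phi^\lambda$. In place of the blow-up we record the rate at which the spinor decays.

Next:
\begin{enumerate}[(1)]
\setcounter{enumi}{2}
\item Prove a dimension inequality for interpolating solutions, including those which degenerate to a reducible solution on $X$.
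\item Deduce that the two cobordism maps agree on cycles made of irreducible generators.
\end{enumerate}
These are the main new steps. The classes in (2) and (4) span the Floer homology. Therefore we never have to evaluate the boundary-obstructed terms in the cobordism map, and the comparison needs no new gluing theorem.

Finally:
\begin{enumerate}[(1)]
\setcounter{enumi}{4}
\item Apply the comparison to a product cobordism with different cutoffs at its two ends, to show that $\Phi^\lambda$ is independent of $\lambda$ and commutes with $U$.
\end{enumerate}
Here the product cobordism plays the part of Pandit's continuation map.

The finite-dimensional topology is in \S\ref{sec:fin}, and \S\ref{sec:prelim} recalls the two constructions. Steps (1) and (2) are carried out in \S\ref{sec:stat}, steps (3) and (4) in \S\ref{sec:interp}, and step (5) in \S\ref{sec:proof}.

\section{Cellular homology for flows with circle symmetry}\label{sec:fin}

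\subsection{Overview}
Write $G=S^1$. Let $\varphi_t$ be a smooth equivariant flow on a representation $\R^a\oplus\C^b$, and let $S$ be a $G$-invariant isolated invariant set. As in \cite[\S2.5]{Man07}, choose a $G$-invariant isolating block $N$ for $S$. This is a compact manifold of codimension zero whose boundary is the union of an exit set $L$ and an entrance set $L^-$, with the flow transverse to $\partial N$ away from $L\cap L^-$. The Conley index is $N/L$.

Let $A\subset N$ be the set of points whose forward orbit stays in $N$. Flowing until the exit time retracts $N-A$ onto $L$. We will compute $H^G_*(N,L)=H^G_*(N,N-A)$ by stratifying $A$.

\subsection{Levels}
A \emph{stationary orbit} is a $G$-orbit preserved by the flow. A trajectory is \emph{constant} if it lies in a stationary orbit.

\begin{definition}\label{def:cell}
Let $M\ge2$. The flow is \emph{$M$-cellular} if the following three conditions hold.
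\begin{enumerate}[(i)]
\item The stationary orbits in $N$ are a fixed point $\theta$ and finitely many free orbits $x$. They are hyperbolic (in the quotient, for free orbits), and every half-trajectory in $N$ converges to one of them. If $e$ is the codimension of $W^s(\theta)$, the numbers $\gr x=\operatorname{codim}W^s(x)-e$ satisfy $|\gr x|\le2M-3$.
\item Near $\theta$ we are given flags of submanifolds
\[
W^s(\theta)=W^s_0\supset W^s_1\supset\dots\supset W^s_M,\qquad W^u(\theta)=W^u_{-1}\supset W^u_{-2}\supset\dots\supset W^u_{-M},
\]
invariant under $G$ and the flow. Each contains the $G$-fixed points of the preceding one, and has normal representation $\C$ in it at $\theta$.
\end{enumerate}
To state the last condition, define the \emph{levels} $\ell_\pm(\gamma)$ of a trajectory. If $\gamma$ tends to a free orbit $x$ at $\pm\infty$, put $\ell_\pm(\gamma)=\gr x$. If it tends to $\theta$ at $+\infty$, put $\ell_+(\gamma)=2i$, with $i$ maximal such that $\gamma(t)\in W^s_i$ for $t\gg0$. If it tends to $\theta$ at $-\infty$, put $\ell_-(\gamma)=2i+1$, with $i$ minimal such that $\gamma(t)\in W^u_i$ for $t\ll0$. In these two cases we label the end of $\gamma$ by the symbol $\fa_i$, and define $\gr\fa_i$ to be its level.
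\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item Every nonconstant trajectory in $S$ has $\ell_->\ell_+$. If $\ell_-=\ell_++1$, the corresponding unstable and stable manifolds are transverse along it, and there are finitely many such trajectories up to translation and the action of $G$.
\end{enumerate}
\end{definition}

For labels $b,b'$ with $\gr b=\gr b'+1$, let $n(b,b')\in\F$ count the trajectories in (iii) from $b$ to $b'$.

If $\gamma$ ends at the orbit where $\gamma'$ begins, then
\begin{equation}\label{eq:mono}
\ell_+(\gamma)\ge\ell_-(\gamma').
\end{equation}
Indeed, equality holds at a free orbit, while at $\theta$ the left side is nonnegative and the right side is negative. With (iii), this shows that both levels strictly decrease along the nonconstant pieces of a broken trajectory.

Let $A_j\subset A$ consist of the points whose forward trajectory has $\ell_+\ge j$, and put $F_j=N-A_{j+1}$. Let $W(b)\subset A$ consist of the points whose forward trajectory has label $b$.

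\begin{lemma}\label{lem:strata}
The sets $A_j$ are closed. For $j<2M$, the set $A_j-A_{j+1}$ is the disjoint union of the $W(b)$ with $\gr b=j$, and these are closed submanifolds of $F_j$ of codimension $e+j$. The set $A_{2M}$ is a submanifold of codimension $e+2M$. A point of $A$ sufficiently near $\theta$ either lies in the local stable manifold of $\theta$ or has $\ell_+\le-2$.
\end{lemma}

\begin{proof}
There are no cycles of trajectories, so a sequence of forward trajectories in $N$ subconverges to a broken trajectory. (The argument is recalled in Lemma \ref{lem:broken}.) The level $\ell_+$ of the last piece is at least the limiting level of the sequence, and earlier pieces have larger level. Hence the $A_j$ are closed.

No breaking occurs if the limit point has the same level as the sequence, or if all the trajectories involved tend to $\theta$. In those cases the trajectories enter a local stable manifold by a fixed time. So the strata, and the sets $\overline W_i=\bigcup_{m\ge i}W(\fa_m)$, are embedded submanifolds. They are transverse to $\partial N$ because the flow is tangent to them. For the last assertion, take a sequence tending to $\theta$. If its limit has a nonconstant piece, then the first such piece has $\ell_-\le-1$, so $\ell_+\le-2$.
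\end{proof}

\subsection{The cellular complex}
The fixed part of $S$ is the single point $\theta$. Thus the fixed part of the Conley index is a sphere, and $H^G_*(N^G,L^G)$ is a shifted copy of $H_*(BG)$. For $|i|<M$, let $t_i\in H^G_{e+2i}(N,L)$ be the image of its generator in that degree.

\begin{prop}\label{prop:cell}
Let $C_*$ have as basis the free orbits $x$ and the symbols $\fa_0,\dots,\fa_{M-1}$, and put
\[
\partial x=\sum_b n(x,b)\,b,\qquad\partial\fa_i=0.
\]
Then $C_j=H^G_{e+j}(F_j,F_{j-1})$ for $j<2M$, and the filtration gives isomorphisms $H^G_{e+j}(N,L)\simeq H_j(C_*,\partial)$ for $j\le2M-2$. They send $t_i$ to $[\fa_i]$ if $i\ge0$, and to $[\sum_bn(\fa_i,b)\,b]$ if $i<0$. They are independent of the block $N$.
\end{prop}

\begin{proof}
The flow carries any compact subset of $W(x)$ into a local stable manifold of $x$, so $H^G_*(W(x))$ is $\F$ in degree zero. In the same way $\overline W_i$ has the Borel homology of a point. The Gysin map $H^G_*(\overline W_i)\to H^G_{*-2}(\overline W_{i+1})$ is multiplication by $U$. Hence $H^G_*(W(\fa_i))$ is also $\F$ in degree zero for $i<M$.

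By the Thom isomorphism, $H^G_*(F_j,F_{j-1})$ is $C_j$ in degree $e+j$ and vanishes in other degrees, while $H^G_*(N,F_{2M-1})$ vanishes below degree $e+2M$. The usual argument for cellular homology now applies. The coefficient of $b$ in a class is its intersection number with $W(b)$, counted in $G$-orbits.

Let $D(x)\subset W^u(x)$ be a small invariant disk bundle over $x$, with boundary transverse to the flow. It represents the generator $x$. The orbits in $\partial D(x)\cap W(b)$ correspond to trajectories from $x$ to $b$, which gives the formula for $\partial x$.

Next choose a small invariant disk $D_i$ centered at $\theta$ as follows. For $i<0$, take a disk in $W^u_i$ with boundary transverse to the flow. For $i\ge0$, take a disk transverse to $W^s_{i+1}$ and of complementary dimension. In either case $\dim D_i=e+2i+2$. Its boundary $\Sigma_i$ lies in $F_{2i}$, and $\Sigma_i^G$ misses $A$, by (iii) and Lemma \ref{lem:strata}. The pair $(D_i^G,\Sigma_i^G)$ represents the fixed sphere, and it is equivariantly homotopy equivalent to $(D_i,\Sigma_i^G)$.

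Since $H^G_*(D_i,\Sigma_i)$ vanishes below degree $e+2i+2$, we have
\[
H^G_{e+2i}(\Sigma_i,\Sigma_i^G)\simeq H^G_{e+2i}(D_i,\Sigma_i^G).
\]
So $t_i$ is represented by the fundamental class of $(\Sigma_i-\Sigma_i^G)/G$. For $i<0$, its intersection number with $W(b)$ is $n(\fa_i,b)$. For $i\ge0$, the sphere $\Sigma_i$ meets $W(\fa_i)$ transversely in one orbit, and it misses the other strata of level $2i$ by Lemma \ref{lem:strata}. This proves the formulas for $t_i$, and also shows that $\partial\fa_i=0$.

The canonical equivalence between the Conley indices of two blocks is given by the flow. It preserves levels, and is a diffeomorphism near the stationary orbits, so it induces the identity on $C_*$.
\end{proof}

\section{Seiberg-Witten preliminaries}\label{sec:prelim}

\subsection{Coulomb slices and eigenvalue cutoffs}
Fix an integer $k\ge5$ and a base spin$^c$ connection on $Y$ with flat determinant. The global Coulomb slice is $\ker d^*\oplus\Gamma(\mathbb S)$, and $l$ denotes the sum of $*d$ and the Dirac operator. We define Sobolev norms on the slice using $l$. Let $H$, $V$ and $V_{k+1}$ be its $L^2_k$, $L^2_{k+1/2}$ and $L^2_{k+1}$ completions. We write $|\cdot|$ for the norm of $V$ and $B(R)$ for a closed ball in $V$.

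Choose an admissible perturbation $\fq$ in a large Banach space of tame perturbations \cite[\S\S11.6, 22.1]{KM}. Since $b_1(Y)=0$, we can take $\fq$ so small that there is exactly one reducible stationary point $\theta$. In Coulomb gauge the perturbed Seiberg-Witten flow is
\[
\dot\gamma+l\gamma+c(\gamma)=0,
\]
see \cite[Chapters 5 and 6]{LM}. By Sobolev multiplication and the definition of tameness, $c:H\to H$ is smooth and $G$-equivariant.

Let $\lambda$ run through a sequence of cutoffs tending to infinity, with $\pm\lambda$ outside the spectrum of $l$. Let $p^\lambda$ be the projection onto the span $V^\lambda$ of the eigenvectors with eigenvalues in $(-\lambda,\lambda)$. Put $c_\lambda=p^\lambda c\,p^\lambda$ and $c_\infty=c$. For an interval $J$, set
\[
E(J)=L^2(J,V_{k+1})\cap L^2_1(J,H)\subset C^0(J,V).
\]
A \emph{$\lambda$-trajectory} is a solution of $\dot\gamma+l\gamma+c_\lambda(\gamma)=0$ that lies in $E$ on compact intervals. For $\lambda<\infty$ this equation is the product of the usual approximate flow $\varphi_t$ on $V^\lambda$ with the linear equation on the remaining eigenspaces.

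Bounded subsets of $V$ are precompact in $H$, and $p^\lambda\to1$ uniformly on compact subsets of $H$. Therefore
\begin{equation}\label{eq:conv}
c_\lambda\to c\quad\text{in }C^m(B(R),H),\text{ for all $m$ and $R$.}
\end{equation}

For $R$ large and then $\lambda$ large, $B(R)\cap V^\lambda$ is an isolating neighborhood. A desuspension of its Conley index is $\SWF(Y,\fs)$. The identification with the unperturbed spectrum is by continuation along $s\fq$, $0\le s\le1$ \cite[Chapter 6]{LM}. As usual, we make $\varphi_t$ complete by cutting it off outside $B(3R)$.

\subsection{The monopole Floer complex}
Let $\dots<\mu_{-1}<0<\mu_0<\mu_1<\cdots$ be the eigenvalues of the perturbed Dirac operator at $\theta$. The stationary points in the blow-up are the irreducible orbits $x$ and one point $\fa_i$ for each $\mu_i$. The point $\fa_i$ is boundary-stable for $i\ge0$ and boundary-unstable for $i<0$.

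From now on we shift gradings so that $\gr\fa_0=0$, and we shift the homology of the spectrum by the same amount. Then $\gr\fa_i$ is $2i$ for $i\ge0$ and $2i+1$ for $i<0$.

The reducible complex $\bar C$ has one generator $\fa_i$ in each even degree $2i$, so its differential vanishes. The formulas of \cite[\S22]{KM} therefore simplify. The complex $\check C$ is generated by the $x$ and the $\fa_i$ with $i\ge0$, and
\[
\check\partial x=\sum_b\#\breve M(x,b)\,b,\qquad\check\partial\fa_i=0.
\]
The image $\tau_i\in\HM_{2i}(Y,\fs)$ of $\fa_i\in\bar C$ is $[\fa_i]$ for $i\ge0$ and $[\sum_b\#\breve M(\fa_i,b)\,b]$ for $i<0$. These classes satisfy $U\tau_i=\tau_{i-1}$.

Call a cycle \emph{irreducible} if it is a sum of irreducible generators. Since $\check\partial\fa_i=0$, we have the following.

\begin{lemma}\label{lem:span}
The $\tau_i$ and the classes of irreducible cycles span $\HM_*(Y,\fs)$.
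\end{lemma}

\subsection{Cobordisms}\label{sub:cob}
Give $X$ a metric that is cylindrical near the boundary, and a regular perturbation supported in the collars \cite[\S\S24.1, 24.4]{KM}. Let $X^*$ be $X$ with cylindrical ends attached. We mark stationary points, eigenvalues and other such data on $Y_1$ with primes.

Let $\Delta\in\Z$ be the degree of $\HM(X,\ft)$ in the shifted gradings. It is also the degree of $\Psi(X,\ft)_*$. We use the following facts from \cite[\S\S24.4, 25.3, 27.2, 39.1]{KM}.
\begin{itemize}
\item The irreducible moduli space $M(b,X^*,b')$ is regular of dimension $\gr b+\Delta-\gr b'$, and is finite if this number is zero. The reducible moduli space from $\fa_i$ to $\fa'_{i'}$ is regular of dimension $2i+\Delta-2i'$.
\item On an irreducible generator, the chain map is $\check m(x)=\sum_{b'}\#M(x,X^*,b')\,b'$.
\item The map on $\overline{\mathit{HM}}$ is an isomorphism if $b^+(X)=0$ and vanishes otherwise. Hence
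\begin{equation}\label{eq:towerKM}
\HM(X,\ft)\,\tau_i=\begin{cases}\tau'_{i+\Delta/2}&b^+(X)=0,\\0&b^+(X)>0.\end{cases}
\end{equation}
\end{itemize}

Let $\cU$ be the $L^2_{k+1}$ double Coulomb slice on $X$ \cite{Kh}. The residual gauge group is $G$, and the restrictions $r_0,r_1$ from $\cU$ to the spaces $V$ of the two ends are linear. The perturbed Seiberg-Witten map is $D+Q:\cU\to\cV$. Here $\cV$ is an $L^2_k$ space, $D$ is linear, and $Q$ extends smoothly to $L^2_k$ configurations.

Choose equivariant projections $P_\kappa\to1$ onto increasing finite-dimensional subspaces $\cV_\kappa\subset\cV$. As in (\ref{eq:conv}), $P_\kappa Q\to Q$ with all derivatives on bounded subsets of $\cU$. For a triple of finite cutoffs $\nu=(\lambda_0,\lambda_1,\kappa)$, put $\SW_\nu=D+P_\kappa Q$. We write $\nu=\infty$ for the exact equations. The phrases ``$\nu$ is large'' and ``$\nu\to\infty$'' refer to all three entries, with no relation imposed among them.

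\begin{definition}
A \emph{$\nu$-solution} is a triple $u=(\gamma_0,\xi,\gamma_1)$, where $\xi\in\cU$ solves $\SW_\nu(\xi)=0$ and $\gamma_i$ is a $\lambda_i$-trajectory on $Y_i$ with $\gamma_i(0)=r_i\xi$. Unless we say otherwise, $\gamma_0$ is defined on $(-\infty,0]$ and $\gamma_1$ on $[0,\infty)$. The solution is \emph{reducible} if it is fixed by $G$, and \emph{irreducible} otherwise.
\end{definition}

\begin{lemma}\label{lem:local}
Suppose $\nu_n\to\infty$, or $\nu_n$ is constant. A uniformly bounded sequence of $\nu_n$-solutions has a subsequence that converges, in $\cU$ and in $E$ on compact intervals, to a solution of the limiting equations. The same holds for trajectories, in the interior of their domain.

It is enough to assume $\SW_{\nu_n}(\xi_n)\to0$, and the perturbations may be scaled by numbers $s_n\in[0,1]$. The conclusion also holds for linear equations whose lower order coefficients are uniformly bounded and converge strongly on $L^2_k$.
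\end{lemma}

\begin{proof}
Expansion in eigenvectors of $l$ gives, for $J'$ compact in the interior of $J$,
\[
\|\gamma\|_{E(J')}\le C\big(\|\dot\gamma+l\gamma\|_{L^2(J,H)}+\|\gamma\|_{L^2(J,H)}\big).
\]
Near $t=0$, the same right side controls the positive spectral part of $\gamma_0(0)$ and the negative spectral part of $\gamma_1(0)$. These are the boundary terms in the elliptic estimate for $D$ \cite[Proposition 2]{Kh}. So the analogous estimate holds for triples satisfying the matching conditions.

The sequence is therefore bounded in $\cU$ and locally in $E$. These spaces embed compactly in $L^2_k(X)$ and in $C^0(J',H)$, so the lower order terms converge along a subsequence. Applying the estimates to differences completes the proof.
\end{proof}

A bounded $\infty$-solution has energy bounded in terms of the critical values of the Chern-Simons-Dirac functionals. The compactness theorems of \cite[\S\S10.7, 24.5, 24.6]{KM} (see also \cite[\S4.1]{Kh}) thus give constants $R_X$ and $R$ such that every bounded $\infty$-solution satisfies
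\begin{equation}\label{eq:apriori}
\|\xi\|<R_X/2,\qquad|\gamma_i(t)|<R/2.
\end{equation}
We choose the constants so that this remains true when the perturbations are scaled by any $s\in[0,1]$, and so that the second bound holds for all bounded complete trajectories. We also require $|r_i\xi|\le R/2$ whenever $\|\xi\|\le R_X$.

\subsection{The Bauer-Furuta map}\label{sub:BF}
We recall the construction from \cite{Man03,Man07,Kh}. Let $\cU_\nu$ be the finite-dimensional space of those $\xi$ such that $D\xi\in\cV_\kappa$, the restriction $r_0\xi$ has no component with eigenvalue above $\lambda_0$, and $r_1\xi$ has none with eigenvalue below $-\lambda_1$. Let $B_\nu\subset\cU_\nu$ be the ball of radius $R_X$. Put $\rho_i=p^{\lambda_i}r_i$ and $\rho=(\rho_0,\rho_1)$.

Consider the flow $\hat\varphi_t=(\varphi_{-t},\varphi_t)$ on $V^{\lambda_0}\times V^{\lambda_1}$, and let $\hat B$ be the product of the balls of radius $R$. Let $K_1$ and $K_2$ be the images under $\rho$ of the subsets of $B_\nu$ and $\partial B_\nu$ on which $\|\SW_\nu\|\le\epsilon$. For $\nu$ large and $\epsilon$ small, Lemma \ref{lem:local} and (\ref{eq:apriori}) have two consequences:
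\begin{itemize}
\item no forward orbit starting in $K_2$ stays in $\hat B$;
\item a forward orbit which starts in $K_1$ and stays in $\hat B$ stays in its interior.
\end{itemize}
Under these conditions, \cite[Theorem 4]{Man03} constructs an index pair $(\hat N,\hat L)$ in $\hat B$ containing $(K_1,K_2)$. By its construction, $\hat N$ is positively invariant in $\hat B$, and $\hat L$ contains no point whose forward orbit stays in $\hat B$.

Choose isolating blocks $N_0,N_1$ inside the two balls. The duality map of \cite[\S2.5]{Man07} is a map
\[
\eta:N_0/L_0\wedge N_0/L_0^-\to(V^{\lambda_0})^+
\]
depending on a small $\delta>0$. It vanishes only at pairs $(z,y)$ with $|z-y|\le4\delta$. On any prescribed compact subset of the interior of $N_0$ it can be taken to be $z-y$ when $|z-y|<\delta$, and the basepoint otherwise. Here and below, we identify a ball modulo its boundary with a one-point compactification.

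Using the flow formula for the equivalence between index pairs \cite[Lemma 4.7]{Sal85}, we obtain the following representative of $\Psi(X,\ft)$ for every sufficiently large $T$:
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Psi_T:N_0/L_0\wedge B_\nu/\partial B_\nu\to(V^{\lambda_0})^+\wedge\cV_\kappa^+\wedge N_1/L_1,\\
\Psi_T(z,\xi)=\big(\eta(z,\varphi_{-3T}\rho_0\xi),\ \SW_\nu(\xi),\ \varphi_{3T}\rho_1\xi\big).
\end{gathered}
\end{equation}
This formula applies when
\begin{equation}\label{eq:cond}
\|\SW_\nu(\xi)\|<\epsilon,\qquad\hat\varphi_{[0,2T]}\rho\xi\subset\hat N-\hat L,\qquad\hat\varphi_{[T,3T]}\rho\xi\subset(N_0-L_0^-)\times(N_1-L_1),
\end{equation}
and otherwise the value is the basepoint.

The two conditions on $K_1$ and $K_2$ hold uniformly when the perturbations are scaled by $s\in[0,1]$. Carrying out the construction with the parameter $s$ shows that (\ref{eq:Psi}) corresponds, under continuation, to the unperturbed invariant. Its stable class is independent of $\nu$.

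We also use the standard description of the fixed part of $\Psi(X,\ft)$ \cite[\S9]{Man03}: it is a map of spheres induced by a linear inclusion of codimension $b^+(X)$.

\subsection{The $U$-action}\label{sub:U}
We need one variant of this setup. Add a summand $\C$ to $\cV$ and to every $\cV_\kappa$, and add to $D$ a component $\zeta$, which is a continuous complex linear functional of the spinor on $X$.

The functional $\zeta$ defines a section of the line bundle with Euler class $U$ on the blown-up configuration space of $X$. By Sard's theorem, a generic $\zeta$ is transverse to all the moduli spaces, including the reducible ones. The cut-down moduli spaces then define the map $U\circ\HM(X,\ft)$ \cite[\S4.11]{KMOS}. On the other side, scaling $\zeta$ to zero shows that (\ref{eq:Psi}) now induces $U\circ\Psi(X,\ft)_*$.

The dimension formulas and the formula for $\check m(x)$ hold for the cut-down spaces with $\Delta-2$ in place of $\Delta$. Sections \ref{sec:stat} and \ref{sec:interp} use only these formulas, and so they apply to both versions.

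\section{Stationary points and trajectories}\label{sec:stat}

Fix weights $w_i\in(\mu_{i-1},\mu_i)$ for $i\in\Z$, with $w_0=0$. Fix also $M\ge2$ such that all irreducible stationary points satisfy $|\gr x|\le2M-3$. In this section all trajectories lie in $B(2R)$, and the meaning of ``large'' may depend on $M$ and $R$. Statements about forward half-trajectories have time-reversed versions, which we use without comment.

\subsection{Local structure}
We write $\phi$ for the spinor component of a trajectory.

\begin{prop}\label{prop:loc}
The stationary orbits $b$ of the exact flow have disjoint closed invariant neighborhoods $O_b\subset\operatorname{int}B(R)$ such that the following hold for all large $\lambda\le\infty$.
\begin{enumerate}[(a)]
\item The set $O_b$ contains a unique stationary orbit $b_\lambda$. It is hyperbolic and tends to $b$ as $\lambda\to\infty$. Every half-trajectory in $O_b$ converges to it, and every complete trajectory in $O_b$ is constant.
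\item The local stable manifold of $b_\lambda$ is parametrized by an equivariant embedding of a fixed Hilbert manifold, and these embeddings converge in $C^1$ as $\lambda\to\infty$. The same is true of the submanifolds $W^s_i\subset W^s(\theta_\lambda)$ defined by
\[
e^{w_it}\phi\in E[0,\infty)\qquad(0\le i\le M),
\]
and of the submanifolds $W^u_i\subset W^u(\theta_\lambda)$ defined by
\[
e^{w_{i+1}t}\phi\in E(-\infty,0]\qquad(-M\le i\le-1).
\]
They form flags as in Definition \ref{def:cell}(ii).
\item Let $w=w_i$ with $|i|\le M$. A trajectory in $O_\theta$ on $[0,T]$, $T\ge1$, satisfies
\begin{equation}\label{eq:spin}
\|e^{wt}\phi\|_{E[0,T]}\le C\big(|\phi(0)|+e^{wT}|\phi(T)|\big),
\end{equation}
with $C$ independent of $T$ and $\lambda$. For $T=\infty$ the estimate holds without the last term, provided the left side is finite. The same estimates hold for solutions of the linearized spinor equation along a reducible trajectory in $O_\theta$.
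\end{enumerate}
\end{prop}

\begin{proof}
Near a free orbit we work in the quotient by $G$. We identify the quotient with the affine hyperplane through a point $y$ of the orbit that is $L^2$-orthogonal to the orbit. This adds to $c_\lambda$ a multiple of the infinitesimal action of $G$. The coefficient is a smooth function on $H$ near $y$, because $y$ is smooth, so (\ref{eq:conv}) still holds. Near $\theta$ we work in $V$ itself.

In both cases the linearization $\mathcal A$ of the exact equation is conjugate to a Hessian of the perturbed functional. It is invertible and self-adjoint for a suitable inner product, and its powers define equivalent Sobolev norms. If $w$ is not an eigenvalue, expansion in eigenvectors gives
\begin{equation}\label{eq:green}
\|e^{wt}v\|_{E[0,T]}\le C\big(\|e^{wt}(\dot v+\mathcal Av)\|_{L^2([0,T],H)}+|\Pi^{>w}v(0)|+e^{wT}|\Pi^{<w}v(T)|\big),
\end{equation}
uniformly in $T\ge1$. Here $\Pi^{>w}$ and $\Pi^{<w}$ are spectral projections of $\mathcal A$. For $T=\infty$ we omit the last term and take $v$ in the weighted space. The data on the right can be prescribed arbitrarily. At $\theta$ the operator $\mathcal A$ splits into form and spinor parts, and we may use different weights for the two.

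The inverse function theorem and (\ref{eq:conv}) give $b_\lambda$. In coordinates centered at $b_\lambda$, the equation reads
\[
\dot v+\mathcal Av+\mathcal N_\lambda(v)=0,\qquad\mathcal N_\lambda(0)=0.
\]
On a small ball, and for large $\lambda$, the derivative of $\mathcal N_\lambda:V\to H$ is as small as we like. So $\mathcal N_\lambda$ can be absorbed in (\ref{eq:green}).

Take $w=0$. A half-trajectory in $O_b$ is then bounded in $E[0,T]$ independently of $T$. Hence it lies in $E[0,\infty)$ and tends to zero. The estimate on $[-T,T]$ now shows that a complete trajectory in $O_b$ is constant. The same argument for the linearized equation gives hyperbolicity. This proves (a).

At $\theta$, write $v=(a,\phi)$. By equivariance, the spinor component $\mathcal N^1_\lambda$ vanishes when $\phi=0$. Thus
\[
\mathcal N_\lambda^1(a,\phi)=\Big(\int_0^1D_\phi\mathcal N^1_\lambda(a,s\phi)\,ds\Big)\phi,
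\]
and the operator in parentheses is small. Absorbing it in the spinor part of (\ref{eq:green}) proves (c).

For (b), prescribe $\Pi^{>0}v(0)$ and solve by the contraction principle in $E[0,\infty)$. For $W^s_i$, use weight $0$ on $a$ and weight $w_i\ge0$ on $\phi$. The nonlinear term is still $C^1$ with small derivative on a small ball of this weighted space, since $\|D_a\mathcal N^1_\lambda(a,\phi)\|\le C|\phi|$. It converges in $C^1$ as $\lambda\to\infty$, by (\ref{eq:conv}) with $m=2$. The resulting manifolds are therefore graphs over balls in spectral subspaces of $\mathcal A$, and they converge in $C^1$. After shrinking $O_b$, the estimates above show that they contain all half-trajectories in $O_b$ with the stated decay. Each step in the flags removes one eigenspace of the Dirac operator, which is a copy of $\C$.
\end{proof}

We now define the levels $\ell_\pm$ of a convergent $\lambda$-trajectory as in Definition \ref{def:cell}, using the Floer grading $\gr x$ at the orbit $x_\lambda$. For a $\nu$-solution with convergent ends, put $\ell_-(u)=\ell_-(\gamma_0)$ and $\ell_+(u)=\ell_+(\gamma_1)$.

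Let $\sigma^\pm_\lambda$ be the parametrizations from (b) for given labels. For $T$ large, trajectories with those labels are described by zeros of
\begin{equation}\label{eq:Theta}
\Theta_\lambda(v_-,\gamma,v_+)=\big(\dot\gamma+l\gamma+c_\lambda(\gamma),\ \gamma(-T)-\sigma^-_\lambda(v_-),\ \gamma(T)-\sigma^+_\lambda(v_+)\big),
\end{equation}
where $\gamma\in E[-T,T]$. There is an analogous map $\Theta_\nu$ for $\nu$-solutions. Its variables include $\xi$, $\gamma_0|_{[-T,0]}$ and $\gamma_1|_{[0,T]}$, and its components include $\SW_\nu(\xi)$ and $\gamma_i(0)-r_i\xi$. By (\ref{eq:conv}) and (b), these maps converge in $C^1$ on bounded sets to the maps $\Theta_\infty$. We call a solution \emph{regular} if the derivative of $\Theta$ is onto.

\subsection{Comparison with the blow-up}

\begin{prop}\label{prop:dict}
Up to the action of $G$, the bounded irreducible $\infty$-trajectories are the irreducible elements of the moduli spaces $M(b,b')$ of \cite{KM}. Here $b$ is irreducible or boundary-unstable, $b'$ is irreducible or boundary-stable, and
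\[
\ell_-=\max(\gr b,\,1-2M),\qquad\ell_+=\min(\gr b',\,2M).
\]
If $\ell_->1-2M$ and $\ell_+<2M$, the trajectory is regular, and $\ker D\Theta_\infty$ modulo the $G$-direction is the tangent space to $M(b,b')$. The same holds for $\infty$-solutions and the spaces $M(b,X^*,b')$.
\end{prop}

\begin{proof}
On irreducible configurations the blow-down is a diffeomorphism. Coulomb projection identifies solutions on a finite cylinder modulo gauge with trajectories modulo $G$ \cite[Chapter 5]{LM}, and the double Coulomb slice does the same for $X$ \cite{Kh}. The moduli spaces of \cite{KM} are fiber products of these spaces with moduli spaces on half-cylinders, and their regularity is the transversality of the fiber product \cite[\S\S24.2--24.4]{KM}. On each compact piece the linearized equation is onto, by unique continuation. So it remains to identify the half-cylinder moduli spaces, with their tangent spaces, with our stable manifolds. At an irreducible orbit this is again \cite[Chapter 5]{LM}.

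For a trajectory tending to $\theta$, write $\phi=s\chi$ with $\|\chi\|_{L^2}=1$, so that $\dot s=-\Lambda s$. The function $\Lambda$ is nonincreasing up to an integrable error \cite[\S10.9]{KM}, and an exponential upper bound on $s$ prevents it from tending to $-\infty$. Thus $\Lambda$ is bounded, and the blown-up trajectory converges exponentially to some $\fa_i$ \cite[\S\S13, 16]{KM}. It follows that $s$ is comparable to $e^{-\mu_it}$. Hence $i\ge0$, and the trajectory lies in $W^s_m$ exactly when $m\le i$.

A tangent vector $(a_1,s_1,\chi_1)$ to the blown-up moduli space solves the linearized equations and decays exponentially. Linearizing $\dot s=-\Lambda s$ shows that $s_1/s$ is bounded. So $\phi_1=s_1\chi+s\chi_1$ is $O(e^{-\mu_it})$, and $(a_1,\phi_1)$ is tangent to $W^s_i$.

Conversely, let $(a_1,\phi_1)$ be tangent to $W^s_i$. The coefficients of the linearized equation converge exponentially, and the term coupling $a_1$ to $\phi_1$ is $O(|a_1||\phi|)$. There is no eigenvalue in $[w_i,\mu_i)$. Therefore $e^{\mu_it}\phi_1$ converges exponentially to an element of the $\mu_i$-eigenspace, which is a complex line. After subtracting a vector tangent to the $G$-orbit, the corresponding variation $(a_1,s_1,\chi_1)$ decays exponentially. The two tangent spaces therefore agree.
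\end{proof}

In particular, $\ell_->\ell_+$ for every nonconstant bounded $\infty$-trajectory. Such a trajectory cannot be reducible, since it would then run from $\theta$ to itself.

\subsection{Broken limits}

\begin{lemma}\label{lem:broken}
Let $\lambda_n\to\infty$, and let $\gamma_n$ be $\lambda_n$-trajectories on $[0,T_n]$, where $T_n\to\infty$ or $T_n=\infty$. Suppose $\gamma_n$ converges on compact sets. Then a subsequence converges to a broken trajectory, in the following sense.

There are finitely many sequences of times about which $\gamma_n$ converges on compact sets to $\infty$-trajectories, called the pieces. The first piece is centered at time $0$, and the others are nonconstant. Consecutive pieces meet at a stationary orbit $b$, and $\gamma_n$ lies in $O_b$ between them. After the last piece, $\gamma_n$ stays in the neighborhood $O_b$ of its limit, either forever or until a bounded time before $T_n$. If $T_n=\infty$, the last piece has $\ell_+\ge\limsup\ell_+(\gamma_n)$.
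\end{lemma}

\begin{proof}
The limit on compact sets converges to an orbit $b$. Choose a time after which it lies in the interior of $O_b$, and consider the first later time at which $\gamma_n$ reaches $\partial O_b$. If there is no such time, or if it is within a bounded distance of $T_n$, we stop. Otherwise these exit times tend to infinity, and we center $\gamma_n$ at them. By Lemma \ref{lem:local} a subsequence converges to a complete trajectory, which lies in $O_b$ for $t\le0$ and on $\partial O_b$ at $t=0$. This is a nonconstant trajectory starting at $b$, and we repeat the argument with it. The process ends because levels decrease.

The last assertion is clear at a free orbit. At $\theta$ it follows from (\ref{eq:spin}) with $T=\infty$, since the uniform weighted bound passes to the limit.
\end{proof}

\begin{prop}\label{prop:cyl}
For $\lambda$ large, the following hold.
\begin{enumerate}[(a)]
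\item Every half-trajectory converges to a stationary orbit $b_\lambda$, and every nonconstant complete trajectory has $\ell_->\ell_+$. Lemma \ref{lem:broken} also holds for the constant sequence $\lambda_n=\lambda$, with $\lambda$-trajectories as pieces.
\item If $\gr b=\gr b'+1$, the trajectories with labels $b,b'$ are regular. Up to translation and the action of $G$, they are in bijection with $\breve M(b,b')$.
\item The flow on $V^\lambda$ is $M$-cellular, and the gradings in Definition \ref{def:cell} are the Floer gradings.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:broken} to a sequence of half-trajectories with $\lambda_n\to\infty$, after translating by one unit of time. Each of them eventually stays in some $O_b$, and so converges. This proves the first claim of (a).

A nonconstant complete trajectory has a point outside all the $O_b$. Center a sequence of such trajectories at such points, and apply the lemma in both time directions. All pieces of the limit are nonconstant. By (\ref{eq:mono}), $\ell_-(\gamma_n)-\ell_+(\gamma_n)$ is eventually at least the number of pieces. This proves the inequality in (a). The proof of Lemma \ref{lem:broken} now applies to a fixed large $\lambda$.

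If the difference of levels is one, the limit has one piece and the same labels as the sequence. By Proposition \ref{prop:dict} it is a regular zero of $\Theta_\infty$, and the kernel of the derivative is spanned by translation and the $G$-action. Restrict (\ref{eq:Theta}) to a slice for these two symmetries. The inverse function theorem gives exactly one nearby zero of $\Theta_\lambda$, and it is regular. There are finitely many possible limits, so (b) follows.

For finite $\lambda$, a bounded complete trajectory lies in $V^\lambda$. Each stable manifold is the product of its intersection with $V^\lambda$ and the eigenspaces above $\lambda$, and similarly for unstable manifolds. Hence regularity gives transversality in $V^\lambda$. Finally, \cite[Chapter 9]{LM} shows that the Morse index of $x_\lambda$ minus that of $\theta_\lambda$ is $\gr x-\gr\fa_0$. This proves (c).
\end{proof}

\subsection{Identifying the complexes}
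Propositions \ref{prop:cell} and \ref{prop:cyl} identify the cellular complex with $\check C$ in degrees below $2M$. Composing with the Thom isomorphism and continuation, we obtain the following.

\begin{cor}\label{cor:Phi}
For $j\le2M-2$ and $\lambda$ large, there are isomorphisms
\[
\Phi^\lambda:\widetilde H^G_j(\SWF(Y,\fs))\to\HM_j(Y,\fs),
\]
and $\Phi^\lambda(t_i)=\tau_i$ for $|i|<M$.
\end{cor}

By \cite[Chapter 9]{LM}, the degree of $\fa_0$ in the spectrum is its absolute Floer grading, so $\Phi^\lambda$ preserves absolute gradings. Enlarging $M$ or $R$ changes neither the invariant set nor the relevant part of the filtration, once $\lambda$ is large. It therefore does not change $\Phi^\lambda$.

\section{Interpolating moduli spaces}\label{sec:interp}

Choose $M$ as in \S\ref{sec:stat} for both ends of $X$. From now on, all $\nu$-solutions are required to satisfy $\|\xi\|\le R_X$ and $|\gamma_i(t)|\le2R$. The \emph{interpolating moduli space} $M^\nu(b,b')$ consists of the irreducible $\nu$-solutions with labels $b$ and $b'$, modulo $G$.

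\subsection{The dimension inequalities}

\begin{definition}
We call $\nu$ \emph{good} if $\lambda_0$ and $\lambda_1$ satisfy Propositions \ref{prop:loc} and \ref{prop:cyl}(a), and the following two conditions hold.
\begin{itemize}
\item[(I)] Every irreducible $\nu$-solution satisfies $\ell_-+\Delta\ge\ell_+$.
\item[(R)] Let $-M\le i<M$ and $-M<i'\le M$. Suppose the linearized spinor equation along a reducible $\nu$-solution has a nonzero solution $\psi=(\psi_0,\psi_X,\psi_1)$ with
\begin{equation}\label{eq:weights}
e^{w_{i+1}t}\psi_0\in E(-\infty,0],\qquad e^{w'_{i'}t}\psi_1\in E[0,\infty).
\end{equation}
Then $2i+\Delta\ge2i'$.
\end{itemize}
\end{definition}

The weights in (\ref{eq:weights}) may have either sign, so $\psi$ is allowed to grow.

\begin{lemma}
The value $\nu=\infty$ is good.
\end{lemma}

\begin{proof}
Condition (I) follows from Proposition \ref{prop:dict} and the dimension formula. For (R), unique continuation shows that $\psi$ vanishes on no slice of the ends. It therefore defines a reducible solution in the blow-up of $X^*$. The asymptotic argument in the proof of Proposition \ref{prop:dict} applies to $\psi$, and shows that this solution runs from some $\fa_m$ to some $\fa'_{m'}$. By (\ref{eq:weights}), $m\le i$ and $m'\ge i'$. The reducible moduli space is regular and nonempty, so $2m+\Delta-2m'\ge0$.
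\end{proof}

Condition (R) is needed because irreducible solutions can converge to a reducible solution on $X$. The next lemma carries information about decay rates across a long neck.

\begin{lemma}\label{lem:neck}
Let $\gamma_n$ be $\lambda_n$-trajectories in $O_\theta$ on $[0,T_n]$, with $T_n\to\infty$. Let $w=w_i$ with $|i|\le M$. Suppose $\gamma_n$ converges in $E$ on compact sets to a trajectory whose spinor satisfies $e^{wt}\phi\notin E[0,\infty)$. Then, for large $n$, we have $\phi_n(T_n)\ne0$ and
\[
\|e^{w(t-T_n)}\phi_n\|_{E[0,T_n]}\le C|\phi_n(T_n)|.
\]
\end{lemma}

\begin{proof}
If $e^{wT_n}|\phi_n(T_n)|$ were bounded along a subsequence, (\ref{eq:spin}) would give $e^{wt}\phi\in E[0,\infty)$. So this quantity tends to infinity, and it dominates the bounded term $|\phi_n(0)|$ in (\ref{eq:spin}). Now divide by $e^{wT_n}$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $\nu_*$ be good. Suppose either that $\nu_n\to\infty=\nu_*$, or that $\nu_n=\nu_*$ is finite. Let $u_n$ be $\nu_n$-solutions with $\ell_+(u_n)=j'$, and assume one of the following.
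\begin{enumerate}[(a)]
\item The $u_n$ are irreducible and $\ell_-(u_n)=j$.
\item The value $\nu_*$ is finite, $\gamma_{0,n}$ is defined on $[-T_n,0]$ with $T_n\to\infty$, and $\gamma_{0,n}(-T_n)$ converges to a point of $V^{\lambda_0}$ whose forward trajectory has $\ell_+\le j<2M$.
\end{enumerate}
Then $j+\Delta\ge j'$. If equality holds in case (a), a subsequence converges without breaking to an irreducible $\nu_*$-solution with levels $j$ and $j'$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:local} and \ref{lem:broken}, a subsequence converges to a chain of pieces on $Y_0$, followed by a $\nu_*$-solution $u$, followed by a chain of pieces on $Y_1$. In case (b) the first chain is nonempty. It starts with the trajectory of the given point, since on $V^{\lambda_0}$ we are solving an ordinary differential equation and the remaining components of $\gamma_{0,n}$ are exponentially small near $-T_n$. Apart from this initial piece, all pieces on the cylinders are nonconstant, and hence irreducible.

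\emph{Suppose $u$ is irreducible.} Since levels decrease along the chains, $\ell_-(u)\le j$ and $\ell_+(u)\ge j'$. Condition (I) gives $j+\Delta\ge j'$. In case (a) this inequality is strict if either chain is nonempty. This proves the proposition when $u$ is irreducible.

\emph{Suppose $u$ is reducible.} Its ends converge to $\theta$ and $\theta'$. Choose $T_*$ so that $\gamma_{0,n}$ lies in $O_\theta$ on an interval $I_n^-$ ending at $-T_*$, and $\gamma_{1,n}$ lies in $O_{\theta'}$ on an interval $I_n^+$ starting at $T_*$. Each interval extends as far as the adjacent piece, or is a half-line if there is no such piece. Let $\phi_n$ be the spinor of $u_n$, and put
\[
s_n=\|\phi_n|_X\|_{\cU}+\sup_{[-T_*,0]}|\phi_{0,n}|+\sup_{[0,T_*]}|\phi_{1,n}|.
\]
We claim that there are integers $i,i'$, in the ranges allowed by (R), such that
\begin{equation}\label{eq:claim}
\|e^{w_{i+1}t}\phi_{0,n}\|_{E(I_n^-)}\le Cs_n,\qquad\|e^{w'_{i'}t}\phi_{1,n}\|_{E(I_n^+)}\le Cs_n,
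\end{equation}
and such that $2i\le j$ and $j'\le2i'$, with $2i<j$ in case (a).

If there is a piece just before $u$, define $i$ by letting $2i$ be its level $\ell_+$. Then $2i\le j$, with strict inequality in case (a), and $i<M$. This piece does not lie in $W^s_{i+1}$, so Lemma \ref{lem:neck} gives the first estimate. If there is no such piece, we are in case (a) and $j=2i+1$ for some $i<0$. The estimate is then the half-line case of (\ref{eq:spin}).

If there is a piece just after $u$, define $i'$ by letting $2i'+1$ be its level $\ell_-$. Then $2i'+1>j'\ge3-2M$, so $2i'\ge j'$ and $i'>-M$. This piece does not lie in $W^u_{i'-1}$, so the time-reversed Lemma \ref{lem:neck} gives the second estimate. If there is no such piece, then $j'=2i'$ for some $i'\ge0$, and we use (\ref{eq:spin}) again. This proves the claim.

We have $s_n\ne0$ for large $n$. This follows from Lemma \ref{lem:neck} if either chain is nonempty, and otherwise from (\ref{eq:claim}) and the irreducibility of $u_n$.

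The spinor components of $c_\lambda$ and $P_\kappa Q$ vanish on reducible configurations. As in the proof of Proposition \ref{prop:loc}, $\phi_n$ therefore solves a linear equation, whose coefficients converge on compact sets to those of the linearized spinor equation along $u$. By (\ref{eq:claim}), the solutions $\phi_n/s_n$ are bounded on every compact part of $X^*$. Lemma \ref{lem:local} gives a subsequence converging to a solution $\psi$ of the linearized equation. The convergence holds in the norm defining $s_n$, so $\psi\ne0$. The bounds (\ref{eq:claim}) imply (\ref{eq:weights}). Now (R) gives
\[
j'\le2i'\le2i+\Delta\le j+\Delta,
\]
and the last inequality is strict in case (a).
\end{proof}

\begin{cor}\label{cor:good}
All sufficiently large $\nu$ are good.
\end{cor}

\begin{proof}
There are finitely many possible levels. If (I) failed along a sequence $\nu_n\to\infty$, we could assume the levels constant, contradicting Proposition \ref{prop:limit}(a) with $\nu_*=\infty$.

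Suppose (R) fails along such a sequence, for fixed $i$ and $i'$. The reducible solutions subconverge without breaking, because there are no nonconstant reducible trajectories. Normalize the spinors $\psi_n$ as in the last proof. They satisfy (\ref{eq:claim}) by the half-line case of Proposition \ref{prop:loc}(c). Their limit contradicts (R) for $\nu=\infty$.
\end{proof}

\subsection{Zero-dimensional moduli spaces}

\begin{prop}\label{prop:bij}
Let $x$ be irreducible, and let $b'$ be a generator of $\check C(Y_1)$ with $\gr b'=\gr x+\Delta<2M$. For $\nu$ large, $M^\nu(x,b')$ consists of regular solutions and is in bijection with $M(x,X^*,b')$. These solutions satisfy $\|\xi\|<R_X$ and $|\gamma_i(t)|<R$.
\end{prop}

\begin{proof}
The set $M(x,X^*,b')$ is finite. By Proposition \ref{prop:dict}, its elements are regular zeros of $\Theta_\infty$, at which the kernel of the derivative is the $G$-direction. Apply the inverse function theorem on a slice for $G$. Near each element there is exactly one zero of $\Theta_\nu$, and it is regular. It has the correct labels by (I), and it satisfies the stated bounds by (\ref{eq:apriori}). By the equality case of Proposition \ref{prop:limit}(a), there are no other solutions when $\nu$ is large.
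\end{proof}

\subsection{The Bauer-Furuta map on irreducible cycles}

\begin{prop}\label{prop:irr}
Let $\fz\in\check C_j(Y_0)$ be an irreducible cycle, and suppose that $j$ and $j'=j+\Delta$ have absolute value at most $2M-3$. For all large $\nu$,
\[
\Phi^{\lambda_1}\,\Psi(X,\ft)_*\,(\Phi^{\lambda_0})^{-1}[\fz]=[\check m(\fz)].
\]
\end{prop}

\begin{proof}
Fix a good $\nu$ for which Proposition \ref{prop:bij} holds. Let $\alpha\in H^G_{e+j}(N_0,L_0)$ correspond to $[\fz]$.

\emph{Step 1: a representative for $\alpha$.} Let $D(\fz)$ be the union of the unstable disk bundles $D(x)$ over the generators $x$ occurring in $\fz$. The class $\alpha$ lifts to a class in $H^G_{e+j}(F_j,L_0)$ whose image in $C_j$ is $\fz$. It is therefore represented by the sum of a fundamental chain of $D(\fz)$ and a chain supported in a compact invariant set $K'\subset F_{j-1}$. We may assume $\partial D(\fz)\subset K'$. Put $K=D(\fz)\cup K'\subset F_j$.

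The flow, stopped on $L_0$, preserves the filtration. After applying it for a short time, we may assume that $K\cap L_0^-\subset L_0$.

\emph{Step 2: points mapping to the stable set.} Let $Z=\{y:\varphi_{[0,1]}y\subset N_0\}$. This compact set misses $L_0$, so $K\cap Z$ lies in the interior of $N_0$. Choose the duality map so that $\eta(z,y)=z-y$ for nearby $z,y$ in a neighborhood of $K\cap Z$. If $\delta$ is small, the only zeros of $\eta$ on $K\times Z$ are the points with $z=y$. This choice is independent of $T$.

Let $P$ be the target of (\ref{eq:Psi}), and regard the closed sets $A'_m\subset N_1$ as subsets $\{0\}\times\{0\}\times A'_m$ of $P$. Suppose that $T\ge1$, that $z\in K$, and that $\Psi_T(z,\xi)\in A'_m$. By (\ref{eq:cond}), the point $\varphi_{-3T}\rho_0\xi$ lies in $Z$. Hence
\[
z=\varphi_{-3T}\rho_0\xi,\qquad\varphi_{[0,2T]}z\subset N_0,\qquad\SW_\nu(\xi)=0.
\]
Define
\[
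\gamma_i(t)=\varphi_t(\rho_i\xi)+e^{-tl}(1-p^{\lambda_i})r_i\xi.
\]
By the definition of $\cU_\nu$, the second term decays as we move away from $X$ along either end. We obtain a $\nu$-solution with $\gamma_0$ defined on $[-3T,0]$, with $|\gamma_i|\le2R$, and with $\ell_+\ge m$.

\emph{Step 3: the filtration is respected.} We claim that for all large $T$,
\begin{equation}\label{eq:filt}
\Psi_T(K\times B_\nu)\cap A'_{j'+1}=\varnothing,\qquad\Psi_T(K'\times B_\nu)\cap A'_{j'}=\varnothing.
\end{equation}
If the first statement failed for a sequence $T_n\to\infty$, Step 2 would give solutions with $\ell_+\ge j'+1$ whose initial points subconverge to some $z\in K$. The forward orbit of $z$ stays in $N_0$, and $K\subset F_j$, so it has level at most $j$. This contradicts Proposition \ref{prop:limit}(b). The second statement follows in the same way, with $j-1$ in place of $j$.

The Thom isomorphism identifies the homology of $(P-A'_{j'+1},P-A'_{j'})$ with $C'_{j'}$. By (\ref{eq:filt}), the image of $\alpha\times[B_\nu,\partial B_\nu]$ lifts to $P-A'_{j'+1}$, and the part supported in $K'$ contributes nothing to its class in $C'_{j'}$. Thus $\Phi^{\lambda_1}\Psi(X,\ft)_*\alpha$ is represented by the cycle whose coefficient at $b'$ is
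\begin{equation}\label{eq:int}
\sum_{x\in\fz}\Psi_T\big(D(x)\times B_\nu\big)\cdot\big(\{0\}\times\{0\}\times W(b')\big).
\end{equation}

\emph{Step 4: the intersection numbers.} By Step 2, an intersection point in (\ref{eq:int}) gives a $\nu$-solution on a finite interval whose initial point projects into $D(x)$. Extending it backwards along the unstable manifold gives an element of $M^\nu(x,b')$.

Conversely, let $(\gamma_0,\xi,\gamma_1)$ be one of the finitely many elements of $M^\nu(x,b')$. Its ends are bounded, so $\xi\in B_\nu$. The point $\rho\xi$ lies in $K_1\subset\hat N$, and its forward orbit stays in the interior of $\hat B$. By the properties of $(\hat N,\hat L)$, this orbit stays in $\hat N-\hat L$. For large $T$, the orbit lies in the interior of $N_0\times N_1$ after time $T$, and the point $z=\varphi_{-3T}\rho_0\xi$ lies in the interior of $D(x)$. So (\ref{eq:cond}) holds at $\xi$, and $(z,\xi)$ is an intersection point.

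Conditions (\ref{eq:cond}) also hold at all nearby points of $B_\nu$. Indeed, those points map into $K_1$, the set $\hat N$ is positively invariant in $\hat B$, and $\hat L$ is closed. Near the intersection point, $\Psi_T$ is therefore the smooth map
\[
(z,\xi)\mapsto\big(z-\varphi_{-3T}\rho_0\xi,\ \SW_\nu(\xi),\ \varphi_{3T}\rho_1\xi\big).
\]

To check transversality, use the surjectivity of $D\Theta_\nu$. Prescribe an arbitrary element of $\cV_\kappa$ in the equation on $X$, arbitrary elements of $V^{\lambda_i}$ in the matching conditions, and zero in the other components. A solution then has its variation of $\xi$ in $\cU_\nu$. This is because $P_\kappa DQ$ takes values in $\cV_\kappa$, and the tangent spaces to the stable and unstable manifolds have no components in the excluded eigenspaces. So the derivative of $(\SW_\nu,\rho_0,\rho_1)$ on $\cU_\nu$ is onto modulo these tangent spaces, which is the required transversality.

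Hence (\ref{eq:int}) equals $\sum_{x\in\fz}\#M^\nu(x,b')$. By Proposition \ref{prop:bij}, this is the coefficient of $b'$ in $\check m(\fz)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first treat the classes $t_i$. In sufficiently high degrees, the inclusion of the fixed set in a Conley index induces an isomorphism on Borel homology. So $t_i$ is the unique nonzero element of $\widetilde H^G_{2i}(\SWF(Y,\fs))$ for $i\gg0$, and $t_i=U^mt_{i+m}$ in general. This describes $t_i$ for every $i\in\Z$, independently of the cutoff.

The fixed part of $\Psi(X,\ft)$ is an equivalence if $b^+(X)=0$, and is null-homotopic otherwise. Thus $\Psi(X,\ft)_*$ is respectively an isomorphism or zero in high degrees. Since it commutes with $U$, we get
\[
\Psi(X,\ft)_*\,t_i=\begin{cases}t'_{i+\Delta/2}&b^+(X)=0,\\0&b^+(X)>0,\end{cases}
\]
for all $i$. This agrees with (\ref{eq:towerKM}) under the isomorphisms of Corollary \ref{cor:Phi}.

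Fix a degree $j$, and choose $M$ large compared with $j$ and $\Delta$. By Lemma \ref{lem:span}, the previous paragraph and Proposition \ref{prop:irr} together give
\begin{equation}\label{eq:final}
\Phi^{\lambda_1}\circ\Psi(X,\ft)_*=\HM(X,\ft)\circ\Phi^{\lambda_0}\quad\text{in degree }j,
\end{equation}
for all sufficiently large $\lambda_0$ and $\lambda_1$.

Now take $X=[0,1]\times Y$, with the same metric and perturbation at both ends. Its map on $\HM$ is the identity, so (\ref{eq:final}) becomes
\[
\Phi^{\lambda_0}=\Phi^{\lambda_1}\circ\Psi([0,1]\times Y)_*.
\]
Holding $\lambda_1$ fixed, we see that in each degree $\Phi^{\lambda_0}$ is independent of $\lambda_0$ once $\lambda_0$ is large. Define $\Phi_Y$ to be this common value. It is an isomorphism preserving absolute gradings, and its definition involves no cobordism other than the product. Equation (\ref{eq:final}) is then the identity asserted in the theorem.

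The same equation shows that $\Psi([0,1]\times Y)_*$ is the identity. If we use different perturbations at the two ends of the product, it shows that $\Phi_Y$ is compatible with the canonical isomorphisms between the corresponding monopole Floer groups.

It remains to prove that $\Phi_Y$ commutes with $U$. On the classes $t_i$ this holds because $Ut_i=t_{i-1}$ and $U\tau_i=\tau_{i-1}$. For an irreducible cycle $\fz$, apply Proposition \ref{prop:irr} to the product cobordism with the additional equation of \S\ref{sub:U}. It gives $\Phi_Y(U\,\Phi_Y^{-1}[\fz])=U[\fz]$. By Lemma \ref{lem:span}, this completes the proof. \qed

\begin{proof}[Proof of Corollary \ref{cor:sq}]
For integral homology spheres, $d$ is an integer and the spectra involve only integral desuspensions. The total Steenrod square therefore acts on their Borel cohomology, and it commutes with the stable map $\Psi(X,\ft)$. It also commutes with suspension by a trivial real representation.

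Let $\omega$ be the Thom class of the virtual representation $d\C$, so that $\Sq\omega=(1+U)^d\omega$. By the dual of Theorem \ref{thm:main}, $\Psi(X,\ft)^*$ sends the suspension of $y$ to $\omega f(y)$. The Cartan formula gives
\[
\omega\,f(\Sq y)=\Sq\big(\omega f(y)\big)=(1+U)^d\,\omega\,\Sq(f(y)),
\]
and the Thom isomorphism allows us to cancel $\omega$.
\end{proof}

\end{document}
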